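\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\A{\mathsf{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Lip}{Lip}

\title{Ill-posedness for the mean curvature flow of Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that graphical mean curvature flow is uniquely solvable for all Lipschitz initial data if and only if the dimension or the codimension is one. The main result is a compactly supported Lipschitz map from $\R^2$ to $\R^2$, smooth except at one point, which is the initial value of a continuum of global solutions. All of these solutions have bounded slope, are smooth for positive times, satisfy the scale-invariant derivative estimates of the small-data theory, and are limits of flows with smooth initial data. Uniqueness also fails for the homogeneous Dirichlet problem on the half-space and on every smooth bounded planar domain. The mechanism is the instability of the helicoid, passed from each scale to the next by a travelling front. We also show that, when dimension and codimension are at least two, a generic large Lipschitz datum has no solution of bounded slope.
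\end{abstract}

\section{Introduction}
\subsection*{Background and formulation of the problem}
The graph of $f(t,\cdot):\Omega\subset\R^d\to\R^N$ moves by mean curvature, up to tangential motion, when
\begin{equation}\label{mcf}
\partial_tf=\A[\nabla f]:\nabla^2f,\qquad
\A[\nabla f]=\Big(\mathrm{Id}+\sum_{\alpha=1}^N\nabla f^\alpha\otimes\nabla f^\alpha\Big)^{-1}.
\end{equation}
We take $\Omega$ to be $\R^d$, a half-space, or a smooth bounded domain, and impose
\begin{equation}\label{data}
f(0,\cdot)=f_0,\qquad f=0\ \text{ on }\partial\Omega .
\end{equation}
The scaling $f\mapsto\mu^{-1}f(\mu^2t,\mu x)$ preserves both \eqref{mcf} and the Lipschitz constant, so Lipschitz data are critical. By a \emph{Lipschitz solution} on $[0,T)$ we mean a solution of \eqref{mcf}--\eqref{data} with
\[
f\in C([0,T)\times\overline\Omega)\cap C^\infty((0,T)\times\overline\Omega),\qquad \sup|\nabla f|<\infty .
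\]
The question of this paper is whether every Lipschitz datum has exactly one such solution.

For entire hypersurfaces it does. Existence is due to Ecker and Huisken \cite{EH89,EH91}, and uniqueness follows from comparison; see \cite[Theorem E.1]{LS}. In higher codimension the known results restrict the datum. Wang \cite{W} proved smoothing when the local Lipschitz constant is small, Koch and Lamm \cite{KL} proved global well-posedness for entire graphs of small slope, and Hershkovits \cite{H} treated sufficiently flat Reifenberg sets. Larger slopes are allowed for certain Lagrangian graphs \cite{CCH,CCY} and for area-decreasing maps \cite{SS}. Recently Chen, Hu, and Nguyen \cite{CHN} developed a critical theory for the Dirichlet problem. They allow any slope, provided that $f_0$ is a $W^{1,\infty}$ limit of smooth functions, and they leave general Lipschitz data aside.

The usual reason given for such restrictions is the minimal cone of Lawson and Osserman \cite{LO}, a singular Lipschitz graph with $d=4$ and $N=3$. It shows that a weak solution need not become smooth. By itself it does not decide whether smooth solutions exist or are unique. Moreover, there are no such cones when $d\leq3$ \cite{FC}. The classical examples of non-uniqueness for mean curvature flow \cite{I} start from hypercones that are not graphs.

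We show that both uniqueness and existence fail already for surfaces in $\R^4$. This is a parabolic counterpart of the non-uniqueness and non-existence theorems of \cite{LO}. The non-uniqueness theorem bears the same relation to \cite{KL,CHN} as the example of Coiculescu and Palasek \cite{CP} bears to the Koch--Tataru theory of the Navier--Stokes equations.

\subsection*{Main results}
We begin with non-uniqueness in the lowest possible dimension and codimension.

\begin{theorem}[Whole space]\label{thm1}
Let $d=N=2$ and $\Omega=\R^2$. There are a compactly supported Lipschitz map $f_0$, smooth away from the origin, a number $\delta_0>0$, and Lipschitz solutions $f^\delta$ on $[0,\infty)$, $0<\delta<\delta_0$, all with initial value $f_0$, such that the following hold.
\begin{enumerate}
\item No two of them agree on a time interval $(0,T)$.
\item With constants independent of $\delta$,
\begin{equation}\label{mainest}
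|\nabla^kf^\delta(t,x)|\leq C_k\big(|x|+\sqrt t\big)^{1-k},\qquad k\geq1 .
\end{equation}
\item Each $f^\delta$ is a locally uniform limit of global smooth solutions whose initial data lie in $C_c^\infty$, are bounded in $W^{1,\infty}$, and converge to $f_0$ in $W^{1,p}$ for all $p<\infty$.
\end{enumerate}
\end{theorem}

The datum is given by a formula. Identify $\R^2$ with $\mathbb C$, let $m$ be a sufficiently large integer, and let $\chi$ be a cutoff. Then
\begin{equation}\label{datum}
f_0(re^{i\theta})=\chi(r)\,\frac r8\,\sin\vartheta\;e^{im\theta},\qquad\text{where}\quad
\log r=\vartheta-\tfrac12\big(1-m^{-2/3}\big)\sin2\vartheta .
\end{equation}
A small copy of it can be placed in any planar domain.

\begin{theorem}[Half-plane and bounded domains]\label{thm2}
Let $d=N=2$, and let $\Omega$ be a half-plane or a smooth bounded domain. There is a Lipschitz datum, compactly supported in $\Omega$ and smooth away from one point, that has a continuum of Lipschitz solutions on $[0,\infty)$. No two of them agree on an interval $(0,T)$, and all of them satisfy
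\begin{equation}\label{domest}
\|\nabla^kf(t)\|_{L^\infty}\leq C_k\min\{t,1\}^{(1-k)/2},\qquad k\geq1 .
\end{equation}
\end{theorem}

For existence, let $X_L$ be the set of $L$-Lipschitz maps $\overline\Omega\to\R^N$ vanishing on $\partial\Omega$. With locally uniform convergence it is completely metrizable.

\begin{theorem}[Non-existence]\label{thm3}
There is $L_0$ with the following property. If $d,N\geq2$ and $L\geq L_0$, then the data that admit a Lipschitz solution on some interval $[0,T)$ form a meagre subset of $X_L$.
\end{theorem}

Together with an argument for curves, these results answer the question for every pair $(d,N)$.

\begin{theorem}[Dichotomy]\label{thm4}
Let $\Omega=\R^d$. If $\min\{d,N\}=1$, every Lipschitz datum has a global Lipschitz solution, which is unique on every interval $[0,T)$. If $\min\{d,N\}\geq2$, some Lipschitz data have a continuum of Lipschitz solutions, and others have none, on every interval $[0,T)$.
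\end{theorem}

\begin{remark}
By \eqref{mainest} and \eqref{domest}, our solutions have finite time-weighted H\"older norms of the type used in \cite{CHN}. Hence some hypothesis like the approximation condition of that paper is needed. By Theorem~\ref{thm1}(3), uniqueness is not restored by admitting only limits of smooth flows. By \eqref{mainest}, the datum is attained smoothly away from the origin.
\end{remark}

\begin{remark}
Adding dummy variables and zero components extends non-uniqueness to $\R^d$ and $\R^d_+$ for all $d,N\geq2$. On bounded domains with $d\geq3$ we prove non-existence only. The Lipschitz constant of \eqref{datum} is large, and we do not determine the least constant for which uniqueness fails.
\end{remark}

\subsection*{Main ideas of the proofs}
As in the program of Jia and \v Sver\'ak \cite{JS}, non-uniqueness comes from an instability that acts on infinitely many scales. We do not use a self-similar solution or spectral theory. The instability is proved by comparison arguments.

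\medskip\noindent
\emph{1. Equivariance.}
We write $f=(\rho+iv)(t,r)\,e^{im\theta}$. For $v=0$ the system is a scalar equation for $\rho$. Counting intersections with explicit minimal annuli bounds its slope for all time. In general $v$ solves a linear homogeneous equation, so it keeps its sign.

\medskip\noindent
\emph{2. Helicoids at every scale.}
The datum crosses zero steeply on the circles $r=e^{j\pi}$. Near $r=1$, after magnification by $m$, its graph is close to a helicoid. We show that it stays so for any fixed multiple of the time $1/m$.

\medskip\noindent
\emph{3. A travelling front.}
The helicoid is unstable \cite{FCS}, and here the unstable direction is $v$. The instability has rate of order $m^2$ and drives a front with speed of order $m$ along the profile curve. In a time of order $1/m$ the front reaches the next scale, whose helicoids are still intact. As a result, $v/r$ is at least doubled from one scale to the next for as long as it is small.

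\medskip\noindent
\emph{4. Shooting from small scales.}
We smooth the datum near the origin, and add there a positive imaginary part chosen so that $\sup v/r=\delta$. Because of the doubling, this supremum can only be attained at scales of order one. It therefore survives when the smoothing is removed.

\medskip
Section~\ref{sec2} contains the parabolic estimates and the equivariant reduction. Theorem~\ref{thm1} is proved in Section~\ref{sec3}, Theorem~\ref{thm2} in Section~\ref{sec4}, and Theorem~\ref{thm3} in Section~\ref{sec5}. The appendix treats curves and completes the proof of Theorem~\ref{thm4}.

\section{Preliminaries}\label{sec2}
This section records the standard facts that we use, and derives estimates for equivariant solutions.

\subsection{Notation}
\begin{itemize}
\item $\chi:[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and satisfies $|\chi'|\leq2$.
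\item $\cH_f=\partial_t-\A[\nabla f]:\nabla^2$. Recall that $(1+|\nabla f|^2)^{-1}\mathrm{Id}\leq\A[\nabla f]\leq\mathrm{Id}$.
\item $\lambda=e^{2\pi}$ is the ratio between consecutive scales.
\end{itemize}

\subsection{Parabolic estimates}
Suppose that $f_0$ is smooth, that its derivatives of each positive order are bounded, and that it is compactly supported in $\Omega$ if $\partial\Omega\neq\emptyset$. Then \eqref{mcf}--\eqref{data} has a unique maximal solution whose derivatives are bounded on compact time intervals. We call it the \emph{classical solution}. It depends smoothly on the datum, and it continues as long as $\nabla f$ is bounded in a parabolic H\"older norm \cite{LSU,Lu}.

\begin{lemma}\label{lem1d}
Let $u$ be a smooth vector-valued solution of $u_t=au_{rr}+B$, where $a$ and $B$ are smooth functions of $(r,u,u_r)$ and $a>0$ is scalar. Suppose that the arguments on which $a$ and $B$ depend stay in a compact set. Then all derivatives of $u$ of positive order satisfy interior bounds. These bounds hold up to the initial time, with constants depending also on the derivatives of the datum.
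\end{lemma}

Indeed, each component of $p=u_r$ solves the scalar equation $p_t=(ap_r+B)_r$ with bounded $B$. It is H\"older continuous by the De Giorgi--Nash theorem, and Schauder estimates then apply \cite[Chapters III--IV]{LSU}.

The next lemma combines the local $W^{2,1}_p$ estimate for coefficients of small oscillation \cite[Chapter IV]{LSU} with the Sobolev embedding. Write $Q_\ell=(t_0-\ell^2,t_0]\times(B_\ell(x_0)\cap\Omega)$.

\begin{lemma}\label{lemosc}
Given $L$ and $\Omega$, there is $\eps_*\in(0,1)$ with the following property. Let $\ell\leq1$, and suppose that $|\nabla f|\leq L$ and $\operatorname{osc}\nabla f\leq\eps_*$ in $Q_\ell$. If $w\in W^{2,1}_\infty(Q_\ell)$ vanishes on $\partial\Omega$ and $|\cH_fw|\leq M\ell^{-1}|\nabla w|+h$ for constants $M,h$, then
\[
\ell\sup_{Q_{\ell/2}}|\nabla w|+\ell^{3/2}[\nabla w]_{1/2;Q_{\ell/2}}\leq C(M)\Big(\sup_{Q_\ell}|w|+\ell^2h\Big).
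\]
Here $[\,\cdot\,]_{1/2}$ is the parabolic H\"older seminorm. The same constants serve for all dilates $R\Omega$ with $R\geq1$.
\end{lemma}

We use the following case of the Sturm theorem of Angenent \cite{A}.

\begin{lemma}\label{sturm}
Let $z$ be a smooth solution of $z_t=az_{rr}+bz_r+cz$ on $[0,T]\times[r_1,r_2]$, with smooth coefficients and $a>0$. Suppose that $z(t,r_1)z(t,r_2)<0$ for all $t$. If $z(0,\cdot)$ has exactly one zero, and that zero is simple, then the same holds for $z(t,\cdot)$ when $0<t<T$.
\end{lemma}

Finally, let $f$ solve \eqref{mcf}, let $\cH_GG=\cE$, and suppose that $|\nabla f|,|\nabla G|\leq L$. For $w=f-G$,
\begin{equation}\label{diff1}
\cH_fw=(\A[\nabla f]-\A[\nabla G]):\nabla^2G-\cE .
\end{equation}
The first term on the right is bounded by $C|\nabla^2G||\nabla w|$. Ellipticity and Young's inequality give
\begin{equation}\label{diff2}
\cH_f|w|^2\leq C|\nabla^2G|^2|w|^2+2|w||\cE| .
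\end{equation}
In particular, suppose that $\Omega=\R^d$, $\cE=0$, $|\nabla^2G|\leq Ct^{-1/2}$, and $w$ is bounded. Then for some $K$ the maximum principle gives
\begin{equation}\label{stab}
\|w(t)\|_{L^\infty}\leq(t/s)^K\|w(s)\|_{L^\infty},\qquad0<s<t .
\end{equation}

\subsection{Equivariant solutions}
Let $d=N=2$, $m\geq4$, and $f=u(t,r)e^{im\theta}$ with $u=\rho+iv$. In polar coordinates the induced metric is
\[
g_{rr}=1+|u_r|^2,\qquad g_{r\theta}=m(\rho v_r-v\rho_r),\qquad g_{\theta\theta}=r^2+m^2|u|^2,
\]
with determinant $D\geq r^2$. The corresponding entries of $e^{-im\theta}\nabla^2f$ are $u_{rr}$, $im(u_r-u/r)$, and $ru_r-m^2u$. Thus \eqref{mcf} becomes
\begin{equation}\label{equ}
Du_t=g_{\theta\theta}u_{rr}+g_{rr}(ru_r-m^2u)-2im\,g_{r\theta}\Big(u_r-\frac ur\Big).
\end{equation}
Its imaginary part reads $\cM_uv=0$, where $\cM_u$ is the linear operator
\begin{equation}\label{defM}
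\cM_u\phi=\phi_t-\frac1D\Big[g_{\theta\theta}\phi_{rr}+g_{rr}(r\phi_r-m^2\phi)
-2m^2(\rho\phi_r-\phi\rho_r)\Big(\rho_r-\frac\rho r\Big)\Big].
\end{equation}
For $v=0$ we obtain the scalar equation
\begin{equation}\label{eqrho}
\rho_t=\frac{\rho_{rr}}{1+\rho_r^2}+\frac{r\rho_r-m^2\rho}{W^2},\qquad W^2=r^2+m^2\rho^2 .
\end{equation}
By uniqueness, a classical solution with equivariant datum is equivariant. It has $v=0$ if this holds initially.

\begin{lemma}\label{lemeq}
Let $u_0\in C_c^\infty((0,\infty);\mathbb C)$ satisfy $|u_0|<r/4$ and $\operatorname{Im}u_0\geq0$. Let $f=ue^{im\theta}$ be the corresponding classical solution on $[0,T]$. Then
\begin{equation}\label{height}
v\geq0,\qquad|u|\leq\min\Big\{\frac r4,\ \frac{r^2}{\sqrt t},\ \max|u_0|\Big\}.
\end{equation}
If moreover $|u_r|\leq L$ and $|\partial_r^ku_0|\leq M_kr^{1-k}$ for all $k$, then
\begin{equation}\label{higher}
|\nabla f|\leq C_0\frac r{\sqrt t},\qquad|\nabla^kf|\leq C_k\big(r+\sqrt t\big)^{1-k}\quad(k\geq1),
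\end{equation}
with constants depending only on $m$, $L$, and the numbers $M_j$.
\end{lemma}

\begin{proof}
Smoothness and equivariance give $f=O(r^2)$ and $\nabla f=O(r)$ at the origin, uniformly on $[0,T]$. Hence the coefficient of $v$ in the equation for $v_t$, namely
\[
m^2D^{-1}\big(2\rho_r(\rho_r-\rho/r)-g_{rr}\big),
\]
is negative near $r=0$. All coefficients are bounded away from $r=0$. The maximum principle gives $v\geq0$, and also $|f|\leq\max|u_0|$.

Where $f\neq0$, write locally $f=|f|e^{i\Theta}$. Since $\partial_\theta\Theta=m$, the Cauchy--Schwarz inequality gives $\nabla\Theta\cdot\A[\nabla f]\nabla\Theta\geq m^2/g_{\theta\theta}$. Therefore
\begin{equation}\label{absorb}
\cH_f|f|=-|f|\,\nabla\Theta\cdot\A[\nabla f]\nabla\Theta\leq-\frac{8|f|}{r^2}\qquad\text{where }0<|f|\leq r/4 .
\end{equation}
The quotient $|f|/r$ tends to zero as $r\to0$ and as $r\to\infty$. At a first point where it equals $1/4$ we would have $0\leq\cH_f(|f|-r/4)\leq-2/r+1/(4r)$. So $|f|<r/4$.

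The function $\beta=r^2/\sqrt t$ satisfies
\[
\cH_f\beta+8\beta/r^2\geq t^{-1/2}\big(-\tfrac12-4+8\big)>0\qquad\text{for }0<r\leq\sqrt t .
\]
It dominates $|f|$ for $r\geq\sqrt t$, and everywhere for small $t$. Comparison with \eqref{absorb} completes \eqref{height}.

Lemma~\ref{lem1d}, applied to \eqref{equ} after rescaling to $r=1$, gives $|\nabla^kf|\leq C_kr^{1-k}$. This proves \eqref{higher} for $r\geq\sqrt t$. For $0<r\leq\sqrt t$, apply the Schauder estimate to the linear equation $\cH_ff=0$ on a cylinder of radius $r/2$. Its coefficients have just been bounded, and $|f|\leq Cr^2/\sqrt t$ there. We obtain $|\nabla f|\leq Cr/\sqrt t$ and $|\nabla^2f|\leq C/\sqrt t$. Thus $|\nabla^2f|+|f_t|\leq C/\sqrt t$ everywhere. Schauder estimates on cylinders of radius $\sqrt t/2$ give the remaining bounds.
\end{proof}

\section{Non-uniqueness on the whole space}\label{sec3}
This section proves Theorem~\ref{thm1}. We first study the scalar equation for large $m$. A \emph{real profile} on $[0,T]$ is a smooth solution of \eqref{eqrho} on $[0,T]\times(0,\infty)$ with $|\rho|\leq r/4$.

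\subsection{A gradient bound for real profiles}
We bound the slope by counting intersections with stationary solutions. This method is familiar for surfaces of rotation; see \cite{AAG}.

\begin{lemma}\label{lemgrad}
For all large $m$, a real profile with $|\rho_r(0,\cdot)|\leq m^{2/3}$ satisfies $|\rho_r|\leq m^2$.
\end{lemma}

\begin{proof}
Put $\tau_0=2m^{-1}\log m$. For $b>0$ consider the arc
\[
r=b\cosh\tau,\qquad h=\frac bm\sinh\big(m(\tau-\tau_0)\big),\qquad\frac{\tau_0}2\leq\tau\leq\frac{3\tau_0}2 .
\]
It satisfies $r_{\tau\tau}=r$, $h_{\tau\tau}=m^2h$, and $r_\tau^2+h_\tau^2=r^2+m^2h^2$. Hence $h$, as a function of $r$, is a stationary solution of \eqref{eqrho}. (It generates a piece of a classical minimal annulus; compare \cite{HO}.) For large $m$ its slope $h'=\cosh(m(\tau-\tau_0))/\sinh\tau$ satisfies
\[
m^{2/3}<\frac m{4\log m}\leq h'\leq m^2 .
\]
As $m\to\infty$, the quotient $h/r$ tends to $-1/2$ at the left endpoint and to $1/2$ at the right endpoint.

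Given $(t_1,r_1)$ with $0<t_1<T$, we can therefore choose $b$ so that the arc passes through $(r_1,\rho(t_1,r_1))$. The difference $z=\rho-h$ solves a linear parabolic equation. It is positive at the left endpoint and negative at the right endpoint for all times, and $z_r(0,\cdot)<0$. By Lemma~\ref{sturm}, $z_r(t_1,r_1)<0$, so $\rho_r(t_1,r_1)<m^2$. The same argument applies to $-\rho$.
\end{proof}

\subsection{Persistence of the initial profile}
For $0\leq\sigma\leq1/2$ define $P_\sigma:(0,\infty)\to\R$ by
\[
\log r=\vartheta-\frac{1-\sigma}2\sin2\vartheta,\qquad P_\sigma(r)=\frac r8\sin\vartheta,\qquad\vartheta\in\R .
\]
Then $P_\sigma(e^\pi r)=-e^\pi P_\sigma(r)$, and
\begin{equation}\label{slopeP}
P_\sigma'=\frac18\Big(\sin\vartheta+\frac{\cos\vartheta}{1-(1-\sigma)\cos2\vartheta}\Big),\qquad|P_\sigma'|\leq\frac1{4\sigma}.
\end{equation}
The zeros $r=e^{j\pi}$ will be called \emph{nodes}. The graph $\Gamma$ of $P_0$ is a smooth curve, regularly parametrized by $\vartheta$, with vertical tangents exactly at the nodes. We regard $P_0'$ as a continuous function with values in $[-\infty,\infty]$. In this sense $P_\sigma'\to P_0'$ locally uniformly as $\sigma\to0$. From now on
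\[
\sigma=m^{-2/3},\qquad P=P_\sigma,\qquad J=[e^{-3\pi},e^{3\pi}].
\]

For a real profile $\rho$, let $\xi=(\xi_1,\xi_2)=(1,\rho_r)/\sqrt{1+\rho_r^2}$ be the unit tangent of its graph, and let
\[
\Box=\partial_t-\frac1{1+\rho_r^2}\partial_r^2-\frac r{W^2}\partial_r .
\]
Then $\Box r=-r/W^2$ and $\Box\rho=-m^2\rho/W^2$. So, for a function $\Phi(t,r,\rho)$ evaluated on the graph,
\begin{equation}\label{chain}
\Box\Phi=\Phi_t-\nabla^2\Phi(\xi,\xi)-\frac{r\Phi_r+m^2\rho\Phi_\rho}{W^2}.
\end{equation}
The derivatives on the right are taken in the $(r,\rho)$ plane. Similarly, \eqref{defM} becomes
\begin{equation}\label{chainM}
\cM_\rho\Phi=\Box\Phi+\frac{m^2}{W^2}\Big[\Phi+2\big(\rho\,\xi\cdot\nabla\Phi-\Phi\xi_2\big)\Big(\xi_2-\frac\rho r\xi_1\Big)\Big].
\end{equation}
The curvature of the graph does not appear in these formulas. It is therefore enough to control the graph in $C^1$.

\begin{lemma}\label{lempers}
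Fix $T_0>0$. For a sequence $m\to\infty$, let $\rho=\rho^m$ be real profiles on $[0,T_0/m]$ with $\rho(0,\cdot)=P$ on $[\lambda^{-2},\lambda^2]$. Then, uniformly on $[0,T_0/m]\times J$, we have $\rho\to P_0$, and $\xi$ converges to the unit tangent of $\Gamma$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Convergence of the graphs.}
We show that $\rho\to P_0$ locally uniformly in $(\lambda^{-2},\lambda^2)$, uniformly in time. Otherwise, along a subsequence, $(r_m,\rho(t_m,r_m))\to p=(p_1,p_2)\notin\Gamma$ with $p_1\in(\lambda^{-2},\lambda^2)$. By decreasing $t_m$ we can replace $p_2$ by any number strictly between $p_2$ and $P_0(p_1)$. So we may assume that $p_2\neq0$.

Take a closed disc of radius $b$ about $p$ that lies over $(\lambda^{-2},\lambda^2)$ and meets neither $\Gamma$ nor $\{\rho=0\}$. By \eqref{chain}, there is $C$ independent of $m$ such that $\Phi=|(r,\rho)-p|^2+Ct$ satisfies $\Box\Phi>0$ wherever the graph is in the disc. For large $m$ the initial graph misses the disc. The maximum principle then gives $\Phi\geq b^2$. This is impossible, because $\Phi\to0$ at $(t_m,r_m)$.

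\medskip\noindent
\textbf{Step 2: A finer bound at the nodes.}
The symmetry $\rho\mapsto-e^{-\pi}\rho(e^{2\pi}t,e^\pi r)$ reduces the analysis at any node to that at $r=1$. We claim that for every $\eps>0$ there is $b>0$ such that, for large $m$,
\begin{equation}\label{fine}
|r-1|\leq\eps\Big(\rho^2+4t+\frac1m\Big)\qquad\text{when }|r-1|\leq b .
\end{equation}
Put $\omega=(1+m^2\rho^2)^{1/2}$ and
\[
\Phi_+=r-1,\qquad\Phi_-=1-r+(1-r)^2+\frac{4\omega}{m^2}.
\]
By \eqref{chain}, $\Box\Phi_+<0$ and $\Box(\rho^2+4t)\geq0$. For $|r-1|\leq1/100$ we have $0.97\leq W^2/\omega^2\leq1.03$, and hence
\begin{align*}
\Box\Phi_-&=\frac{r(3-2r)}{W^2}-2\xi_1^2-\frac{4\xi_2^2}{\omega^3}-\frac{4(\omega^2-1)}{W^2\omega}\\
&\leq\frac3{2\omega^2}-\frac2{\omega^3}-\frac{2(\omega^2-1)}{\omega^3}=\frac3{2\omega^2}-\frac2\omega<0 .
\end{align*}
Since $|r-1|\leq\max\Phi_\pm$, it suffices to check that $\Phi_\pm\leq\eps(\rho^2+1/m)$ on the parabolic boundary.

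We have $\Phi_\pm\leq2|r-1|+4|\rho|/m+4/m^2$. Near $r=1$, uniformly in $\sigma\in[0,1/2]$,
\[
2|r-1|\leq C\big(\sigma|P_\sigma|+|P_\sigma|^3\big),\qquad|P_\sigma|\leq C|r-1|^{1/3}.
\]
Choose $b\leq1/100$ so small that $C|P_\sigma|\leq\eps/2$ for $|r-1|\leq b$. At $t=0$, Young's inequality gives $\Phi_\pm\leq\eps\rho^2+C_\eps m^{-4/3}$. At $|r-1|=b$, Step~1 gives $\Phi_\pm\leq\frac\eps2P_0^2+o(1)\leq\eps\rho^2$. This proves \eqref{fine}.

\medskip\noindent
\textbf{Step 3: Convergence of the tangents.}
Suppose that this fails. Then along a subsequence there are $t_m<T_0/m$ and $r_m\to r_*\in J$ such that $\rho_r(t_m,r_m)$ has a limit in $[-\infty,\infty]$ different from $P_0'(r_*)$. Since $\rho_r(0,r_m)\to P_0'(r_*)$, we may decrease $t_m$ and assume that
\[
\rho_r(t_m,r_m)=k\in\R,\qquad k\neq P_0'(r_*).
\]
Let $h$ be the stationary solution of \eqref{eqrho} with $h(r_m)=\rho(t_m,r_m)$ and $h'(r_m)=k$. Put $\ell=|h(r_m)|+1/m$. As long as $|h'|\leq|k|+1$, the equation gives $|h''|\leq C/(|h|+1/m)$. Hence, for any small $\alpha>0$ and with $C$ independent of $m$ and $\alpha$, the function $h$ exists and satisfies
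\[
|h'-k|\leq C\alpha,\qquad|h|\leq2\ell\qquad\text{on }[r_-,r_+]:=[r_m-\alpha\ell,\,r_m+\alpha\ell].
\]
The difference $z=\rho-h$ has a multiple zero at $(t_m,r_m)$. We obtain a contradiction by checking the hypotheses of Lemma~\ref{sturm} on $[r_-,r_+]$, for fixed small $\alpha$ and large $m$.

If $r_*$ is not a node, then $\ell$ has a positive limit. The derivative $z_r(0,\cdot)$ has a fixed sign and is bounded away from zero. By Step~1, $z(t,\cdot)-z(0,\cdot)\to0$ uniformly, and in particular $z(0,r_m)\to0$. So $z(t,r_-)z(t,r_+)<0$ for all $t$.

If $r_*$ is a node, we may take $r_*=1$. Then $\ell\to0$, and $z_r(0,\cdot)\to+\infty$ uniformly on $[r_-,r_+]$. By \eqref{fine}, $|r_m-1|=o(\ell)$, so $\pm(r_\pm-1)\geq\alpha\ell/2$. Applying \eqref{fine} at $r_\pm$ shows that $|\rho(t,r_\pm)|/\ell\to\infty$ uniformly in $t$. In particular $\rho(t,r_\pm)$ keeps its initial sign. Thus $\pm z(t,r_\pm)>0$ for all $t$.
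\end{proof}

\subsection{The travelling front}
Let $I$ be the interval of values of $r$ on the arc $|\vartheta|\leq\pi/8$ of $\Gamma$. Both $I$ and $\lambda I$ lie in $J$. The next lemma carries a lower bound from the first interval to the second.

\begin{lemma}\label{lemfront}
For all large $m$ there is $t_0>0$ with the following property. Let $\rho$ be a real profile on $[0,\lambda^2t_0]$ with $\rho(0,\cdot)=P$ on $[\lambda^{-2},\lambda^2]$. Then there is a smooth function $\phi$ on $[t_0,\lambda^2t_0]\times J$ such that
\begin{enumerate}
\item[(a)] $\cM_\rho\phi<0$ wherever $\phi\geq0$;
\item[(b)] $\phi<0$ for $r\in\partial J$, $\phi(t_0,\cdot)<0$ outside $I$, and $\phi(t_0,\cdot)\leq4$;
\item[(c)] $\phi(\lambda^2t_0,\cdot)\geq8\lambda$ on $\lambda I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the parameter $\vartheta$ from $\Gamma$ to a smooth function $S(r,\rho)$ on $\{r>0\}$, with $S=\arcsin(8\rho/r)$ near $(1,0)$. Along $\Gamma$ we have $\xi\cdot\nabla S>0$. Fix $\gamma>0$ such that
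\begin{equation}\label{gamma}
2\gamma\leq\frac{\lambda^{-3}}{30},\qquad2\gamma\leq\frac{(\xi\cdot\nabla S)^2}{144}\quad\text{on the part of $\Gamma$ over }J .
\end{equation}
Define $t_0$ by $\gamma m^2(\lambda^2-1)t_0=5\pi m/24$. Since $mt_0$ does not depend on $m$, Lemma~\ref{lempers} applies. On the graph of $\rho$, set
\[
y=\frac{mS}{12},\qquad E=5e^{\gamma m^2(t-t_0)}\sech y,\qquad\phi=E-1 .
\]
For large $m$, Lemma~\ref{lempers} gives $|S|\geq11\pi/4$ on $\partial J$, $|S|\geq\pi/16$ outside $I$, and $|S|\leq9\pi/4$ on $\lambda I$. Consequently,
\[
E\leq10e^{-\pi m/48}\ \text{ on }\partial J,\qquad
E(t_0,\cdot)\leq10e^{-\pi m/192}\ \text{ outside }I,
\]
and $E(\lambda^2t_0,\cdot)\geq5e^{\pi m/48}$ on $\lambda I$. This proves (b) and (c).

For (a), put
\[
q=\tanh y,\qquad U=\frac{m\rho}r,\qquad\zeta=1-\frac1E .
\]
Where $\phi\geq0$ we have $0\leq\zeta\leq1$. There, \eqref{chain} and \eqref{chainM} give
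\begin{equation}\label{key}
\begin{aligned}
\frac{\cM_\rho\phi}{m^2E}={}&\gamma-\frac{(2q^2-1)(\xi\cdot\nabla S)^2}{144}+O\Big(\frac1m\Big)\\
&+\frac1{r^2(1+U^2)}\Big[\zeta+\frac{qUrS_\rho}{12}
-2\Big(\zeta\xi_2+\frac{qUr\,\xi\cdot\nabla S}{12}\Big)\Big(\xi_2-\frac\rho r\xi_1\Big)\Big].
\end{aligned}
\end{equation}
Suppose that (a) fails along a sequence $m\to\infty$. Pass to a subsequence on which the offending points converge to a point of $\Gamma$ and $q,\zeta,U$ converge, the last one in $[-\infty,\infty]$. By Lemma~\ref{lempers}, $\xi$ converges to the tangent of $\Gamma$. We show that the limit of \eqref{key} is at most $-\gamma$, which is a contradiction.

If $|U|\to\infty$, then $|y|\to\infty$. Indeed, either $S$ has a nonzero limit, or the points tend to $(1,0)$, where $y/U\to2/3$. So $q^2\to1$, and the second line of \eqref{key} tends to zero. The claim follows from \eqref{gamma}.

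If $U$ has a finite limit, the limit point is a node $(e^{j\pi},0)$. There $\xi=(0,(-1)^j)$ and $rS_\rho=8(-1)^j$. The limit of \eqref{key} is $\gamma-\Lambda/r^2$, where
\[
\Lambda=\frac49(2q^2-1)+\frac{\zeta+\frac23(-1)^jqU}{1+U^2}.
\]
Since $r^2\leq\lambda^3$, it suffices to show that $\Lambda\geq1/30$.

If $j\neq0$, then $q^2=1$ and $\Lambda\geq\frac49-\frac13=\frac19$. If $j=0$, then $y=2U/3$ in the limit, and $qU\geq0$. For $|y|\geq1$ this gives $\Lambda\geq\frac49(2\tanh^21-1)>0.07$. For $|y|\leq1$ we have $E\geq5\sech1>3$, so $\zeta\geq2/3$. In addition $2q^2-1\geq-(1-y^2)/(1+y^2)$, and
\[
(1-y^2)(1+U^2)=(1-y^2)\big(1+\tfrac94y^2\big)\leq\tfrac54(1+y^2).
\]
Hence $(1+U^2)\Lambda\geq\frac23-\frac59=\frac19$. As $1+U^2\leq13/4$, we get $\Lambda\geq4/117>1/30$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Fix $\eta\in C_c^\infty(1,2)$ with $\eta\geq0$ and $\max\eta(r)/r=1$. For $n\geq1$ and $0\leq\eps\leq1/8$, define
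\[
u_0^{n,\eps}(r)=\chi(r)\big(1-\chi(\lambda^nr)\big)P(r)+i\eps\lambda^{-n}\eta(\lambda^nr).
\]
We now fix $m$ so large that Lemmas~\ref{lemgrad} and~\ref{lemfront} hold and that, by \eqref{slopeP},
\[
|\partial_r\operatorname{Re}u_0^{n,\eps}|\leq m^{2/3},\qquad|\partial_ru_0^{n,\eps}|\leq m^2 .
\]
We also have $|u_0^{n,\eps}|<r/4$, $|u_0^{n,\eps}|\leq1/2$, and $|\partial_r^ku_0^{n,\eps}|\leq M_kr^{1-k}$, uniformly in $n$ and $\eps$. Let $C_k$ be the constants of Lemma~\ref{lemeq} for these $M_k$ and $L=2m^2$.

Let $\cK(T)$ be the set of smooth solutions $u=\rho+iv$ of \eqref{equ} on $[0,T]\times(0,\infty)$ such that $ue^{im\theta}$ satisfies \eqref{higher} and
\[
v\geq0,\qquad|u|\leq r/4,\qquad|\rho_r(0,\cdot)|\leq m^{2/3}.
\]
These conditions are invariant under scaling. The set $\cK(T)$ is compact in $C^\infty_{\rm loc}([0,T]\times(0,\infty))$.

\begin{proposition}\label{propgrow}
There is $\delta_0\in(0,1/8)$ such that the following hold for every $T$ and every $u\in\cK(T)$ with $v\leq\delta_0r$.
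\begin{enumerate}
\item $|u_r|\leq\frac32m^2$.
\item If $T\geq\lambda^2t_0$ and $\rho(0,\cdot)=P$ on $[\lambda^{-2},\lambda^2]$, then
\[
\min_{\lambda I}v(\lambda^2t_0,\cdot)\geq2\lambda\min_Iv(t_0,\cdot).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (1) fails at points $(t_l,r_l)$ for solutions $u^l$ with $\sup v^l/r\to0$. Rescale so that $r_l=1$. The first bound in \eqref{higher} shows that $t_l$ is bounded, so we may assume that $t_l\to t_*$. All derivatives of $u^l$ are uniformly bounded for $r$ in compact subsets of $(0,\infty)$, and the spatial derivatives of $v^l$ tend to zero there. If $t_*=0$, it follows that $\limsup|u^l_r(t_l,1)|\leq m^{2/3}$. If $t_*>0$, a subsequence converges to a real profile for $t<t_*$, and Lemma~\ref{lemgrad} gives $\limsup|u^l_r(t_l,1)|\leq m^2$ along it. Both conclusions are contradictions.

Suppose that (2) fails for solutions $u^l$ with $\sup v^l/r\to0$. A subsequence converges to a real profile $\rho$ on $[0,\lambda^2t_0]$. Let $\phi$ be the function of $(t,r)$ that Lemma~\ref{lemfront} assigns to $\rho$. The set $\{\phi\geq0\}$ is compact, so $\cM_{u^l}\phi<0$ on it for large $l$. Put $a_l=\min_Iv^l(t_0,\cdot)$. By (b) and $v^l\geq0$, the inequality $v^l\geq a_l\phi/4$ holds on the parabolic boundary and wherever $\phi\leq0$. Since $\cM_{u^l}v^l=0$, the maximum principle shows that it holds everywhere. Now (c) gives (2) for $u^l$, a contradiction.
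\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $\delta\in(0,\delta_0)$. Let $u^{n,\eps}e^{im\theta}$ be the classical solution with datum $u_0^{n,\eps}e^{im\theta}$.

\medskip\noindent
\textbf{Step 1: Choice of $\eps$.}
As long as $v\leq\delta_0r$ and $|u_r|\leq2m^2$, Lemma~\ref{lemeq} puts the solution in $\cK$, and Proposition~\ref{propgrow}(1) improves the slope bound. Hence the solution continues, and stays in $\cK$, for as long as $v\leq\delta_0r$. By \eqref{height},
\begin{equation}\label{vr}
\frac vr\leq\min\Big\{\frac r{\sqrt t},\frac1{2r}\Big\}\leq t^{-1/4}.
\end{equation}
In particular $v/r\leq\delta/2$ for $t\geq T_\delta:=16\delta^{-4}$.

For fixed $n$, consider the set of $\eps\in[0,\delta]$ such that the solution exists on $[0,T_\delta]$ and satisfies $\sup v/r<\delta$ there. This set is relatively open, by continuous dependence in $C^1$. It contains $0$ and does not contain $\delta$. Let $\eps_n$ be the least element of its complement. By continuous dependence, $u^n:=u^{n,\eps_n}$ satisfies $v^n\leq\delta r$ for as long as it exists. It is therefore global. By the choice of $\eps_n$, there is a point $(t_n,r_n)$ with
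\[
v^n(t_n,r_n)=\delta r_n .
\]
From \eqref{vr}, $r_n\leq1/(2\delta)$ and $t_n\leq r_n^2/\delta^2$.

\medskip\noindent
\textbf{Step 2: The radii $r_n$ stay away from zero.}
Suppose that $r_n\to0$ along a subsequence. Choose integers $j_n\to\infty$ with $\lambda^{j_n}r_n\in[1,\lambda)$, and put
\[
\tilde u^n(t,r)=\lambda^{j_n}u^n(\lambda^{-2j_n}t,\lambda^{-j_n}r).
\]
A further subsequence converges to a solution $\tilde u$ that lies in $\cK(T)$ for all $T$. It satisfies $\tilde v\leq\delta r$, with equality at some point. With $R_n=\lambda^{j_n-n}$, the datum of $\tilde u^n$ vanishes for $r\leq R_n$ and equals $P$ on $[2R_n,\lambda^{j_n}]$.

Comparison in the disc of radius $R_n$ gives $|\tilde u^n|\leq(r^2+4t)/(4R_n)$ there. Since $\tilde u\neq0$, the sequence $R_n$ is bounded. Thus $\tilde u(0,r)=P(r)$ for all large $r$. Proposition~\ref{propgrow}(2) therefore applies to $\lambda^{-j}\tilde u(\lambda^{2j}t,\lambda^jr)$ for all large $j$. It shows that
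\[
a_j:=\lambda^{-j}\min_{\lambda^jI}\tilde v(\lambda^{2j}t_0,\cdot)\qquad\text{satisfies}\qquad a_{j+1}\geq2a_j .
\]
By the strong maximum principle, $a_j>0$ for large $j$. Hence $a_j\to\infty$, which contradicts $\tilde v\leq\delta r$.

\medskip\noindent
\textbf{Step 3: Passage to the limit.}
The maps $u^ne^{im\theta}$ satisfy \eqref{higher} uniformly. Their time derivatives are therefore bounded by $Ct^{-1/2}$. Their data are bounded in $W^{1,\infty}$ and agree with \eqref{datum} for $r\geq2\lambda^{-n}$. A subsequence converges to a global Lipschitz solution $f^\delta$ with datum \eqref{datum}, and this solution satisfies assertions (2) and (3). By Step~2, the points $(t_n,r_n)$ stay in a compact subset of $[0,\infty)\times(0,\infty)$. Consequently,
\[
\sup_{t,r>0}\ r^{-1}\operatorname{Im}\big(e^{-im\theta}f^\delta\big)=\delta .
\]
So the solutions $f^\delta$ are distinct. By \eqref{stab}, two of them that agreed on an interval $(0,T)$ would agree for all time. This proves (1).
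\end{proof}

\section{Non-uniqueness on the half-plane and on bounded domains}\label{sec4}
This section transfers the solutions $f^\delta$ to a domain. Cutting them off causes an error that vanishes to infinite order at $t=0$, while \eqref{diff2} loses only a fixed power of $t$. A localization of non-unique Navier--Stokes solutions was carried out in \cite{ABC}.

\begin{proof}[Proof of Theorem~\ref{thm2}]
By translation and scaling we may assume that $B_3\subset\Omega$. It suffices to solve the problem with datum \eqref{datum} on $R\Omega$, for one large $R$. Let $F=f^\delta$. All constants below are independent of $\delta$.

\medskip\noindent
\textbf{Step 1: Decay of $F$.}
The datum is supported in $\overline B_2$ and bounded by $1/2$. For $|e|=1$, $\mu>0$, and small $\alpha>0$, the functions
\[
e^{\mu^2t-\mu(x\cdot e-2)}\qquad\text{and}\qquad2(1+t)^{-\alpha}e^{-|x|^2/(4+4t)}
\]
are supersolutions for $\cH_F$ and dominate $|F|$ initially. The first family gives $|F|\leq e^{-(|x|-2)^2/(4t)}$ for $|x|\geq2$. The second function, together with \eqref{mainest} and interpolation, gives $\|F(t)\|_{W^{1,\infty}}\to0$ as $t\to\infty$.

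Take $\eps_*$ and $C_*=C(0)$ from Lemma~\ref{lemosc}, with $L=C_1+2$ and $C_1$ as in \eqref{mainest}. Choose $\eps>0$ with $4(1+C_*)\eps<\eps_*$. Then choose $T\geq1$ such that $|F|,|\nabla F|\leq\eps$ for $t\geq T$.

Let $G=\chi(|x|/R)F$ and $\cE=\cH_GG$, with $R\geq4$. Interpolating between the Gaussian bound and \eqref{mainest}, we find for all $k,n$ that
\begin{equation}\label{error}
|\nabla^k(G-F)|+|\nabla^k\cE|\leq C_{k,n}R^{-1}t^n,\qquad0<t\leq T+1 .
\end{equation}

\medskip\noindent
\textbf{Step 2: Existence up to time $T+1$.}
For $s\in(0,1)$, let $f^s$ be the classical solution on $R\Omega$ with $f^s(s)=G(s)$. Put $f^s=G$ for $t\leq s$, and $w=f^s-G$. As long as $t\leq T+1$ and $|\nabla w|\leq\eps_*/4$, inequality \eqref{diff2} gives
\[
\cH_{f^s}|w|^2\leq Kt^{-1}|w|^2+t|\cE|^2 .
\]
By \eqref{error} and the maximum principle,
\begin{equation}\label{flat}
|w|\leq C_nR^{-1}t^n\qquad\text{for every }n,
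\end{equation}
uniformly in $s$.

Take $\ell=c\sqrt t$, with $c$ so small that $\ell\leq1$ and $\operatorname{osc}\nabla G\leq\eps_*/2$ on the cylinders $Q_\ell$ at time $t$. Lemma~\ref{lemosc}, applied to \eqref{diff1}, gives $|\nabla w|\leq C/R$ and a H\"older bound for $\nabla w$. For large $R$ this improves the assumed bound. Hence $f^s$ exists up to time $T+1$. After enlarging $R$, we also have $|f^s|,|\nabla f^s|\leq2\eps$ on $[T,T+1]$.

\medskip\noindent
\textbf{Step 3: Global existence.}
By the maximum principle, $|f^s|\leq2\eps$ for all $t\geq T$. As long as $|\nabla f^s|\leq\eps_*/2$, Lemma~\ref{lemosc} with $w=f^s$ and $\ell=1$ gives a H\"older bound for $\nabla f^s$ and
\[
|\nabla f^s|\leq2C_*\eps<\eps_*/2\qquad\text{for }t\geq T+1 .
\]
So $f^s$ is global. Schauder estimates give \eqref{domest} for $t\geq2s$. As $s\to0$, a subsequence converges to a Lipschitz solution $\hat f^\delta$ with the required datum.

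\medskip\noindent
\textbf{Step 4: The solutions are distinct.}
Extend $\hat f^\delta$ by zero. By \eqref{error} and \eqref{flat}, $\|\hat f^\delta(t)-f^\delta(t)\|_{L^\infty(\R^2)}=O(t^n)$ for every $n$. If $\hat f^\delta=\hat f^{\delta'}$ for small $t$, then $f^\delta-f^{\delta'}=O(t^n)$ for every $n$. Letting $s\to0$ in \eqref{stab} gives $f^\delta=f^{\delta'}$, and hence $\delta=\delta'$.
\end{proof}

\section{Non-existence}\label{sec5}
This section proves Theorem~\ref{thm3} by inserting small copies of a graph that overturns.

\begin{lemma}\label{lemover}
For $d,N\geq2$ there are $T_1<\infty$ and a smooth, spatially periodic solution $g$ of \eqref{mcf} on $[0,T_1)\times\R^d$ whose gradient is unbounded.
\end{lemma}

\begin{proof}
It suffices to take $d=N=2$. Choose a smooth nondecreasing function $a$ with $a(s)=s$ outside $(1,3)$, with $a=2$ on $[\frac74,\frac94]$, and with $a'>0$ off that interval. Choose $h\in C_c^\infty(1,3)$ with $h=3-s$ on $[\frac74,\frac94]$. For $0\leq\eps<1$, the formula
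\[
X_\eps(se^{i\theta})=\Big(\big((1-\eps)a(s)+\eps s\big)e^{i\theta},\ h(s)e^{i\theta}\Big)
\]
defines an immersion of $\mathbb T^2=\R^2/8\mathbb Z^2$ into $\mathbb T^2\times\R^2$. It is a graph if $\eps>0$. Evolve it by mean curvature, and let $x$ denote its first component.

For $\eps=0$ and $s$ near $2$, the initial metric is $ds^2+(4+h^2)d\theta^2$. At $t=0$ we therefore have $\partial_sx=0$ and $\partial_tx=\Delta x=-2e^{i\theta}/(4+h^2)$. The Jacobian $\det(\partial_sx,\partial_\theta x)$ vanishes there, and its time derivative is $8hh'/(4+h^2)^2<0$. So the Jacobian becomes negative while the flow is still smooth. By continuous dependence, the same happens for a small $\eps>0$.

For this $\eps$, let $T_1>0$ be the first time at which the Jacobian of $x$ vanishes somewhere. For $t<T_1$, the map $x$ is a local diffeomorphism of $\mathbb T^2$ of degree one, so the surface is a graph. At time $T_1$ it has a vertical tangent vector.
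\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Put $L_0=\Lip g(0)+1$. Let $Y_n\subset X_L$ be the set of data that have a Lipschitz solution on $[0,1/n)$ with $\Lip f(t)\leq n$. We show that each $Y_n$ is nowhere dense. Suppose instead that $Y_n$ is dense in a nonempty open set $O$. By Lemma~\ref{lemover} there are $0<t_1<T_1$ and $x_1,x_2$ such that
\begin{equation}\label{steep}
|g(t_1,x_1)-g(t_1,x_2)|>n|x_1-x_2| .
\end{equation}

The set $O$ contains a datum $f_0$ that is constant on a ball. To see this, multiply any element of $O$ by $1-\eps$, and precompose it with a $(1+\eps)$-Lipschitz radial map that collapses a small ball and is the identity outside a ball of radius $\eps$. We may thus assume that $f_0=c$ on $B_{2b}\Subset\Omega$. For small $\eps$, the map
\[
f_0+\eps\chi(|x|/b)\,g(0,x/\eps)
\]
lies in $O$. Choose a datum in $Y_n$ within distance $\eps^2$ of this map on $B_{2b}$, and let $f$ be a corresponding solution. Put
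\[
\tilde f(t,x)=\eps^{-1}\big(f(\eps^2t,\eps x)-c\big),\qquad w=\tilde f-g .
\]
Then $|w(0,\cdot)|\leq\eps$ on $B_{b/\eps}$.

We first bound $w$ by the standard barrier argument for continuity in time. For $|x_0|\leq b/\eps$, let $\omega=\max_{t\leq t_1}|\tilde f(t,x_0)-\tilde f(0,x_0)|$ and $\ell^2=4dt_1$. Comparison on $[0,t_1]\times B_\ell(x_0)$ gives
\[
|\tilde f(t,x)-\tilde f(0,x_0)|\leq n\ell+\omega\,\frac{|x-x_0|^2+2dt}{\ell^2}.
\]
Taking $x=x_0$ shows that $\omega\leq2n\ell$. Hence $|w|\leq M$ on $[0,t_1]\times\overline B_{b/\eps}$, with $M$ independent of $\eps$.

By \eqref{diff2}, $\cH_{\tilde f}|w|^2\leq K|w|^2$ there, with $K$ independent of $\eps$. Therefore
\[
|w|^2\leq\eps^2e^{Kt}\Big(1+M^2\,\frac{|x|^2+2dt}{b^2}\Big).
\]
So $\tilde f(t_1,x_i)\to g(t_1,x_i)$ as $\eps\to0$. Since $\tilde f(t_1,\cdot)$ is $n$-Lipschitz, this contradicts \eqref{steep}.
\end{proof}

\section{Appendix: Curves in arbitrary codimension}
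This section treats $d=1$. The bound on the slope, and the device of dividing by a component of the tangent, go back to the ramps of Altschuler and Grayson \cite{AG}.

\begin{proposition}\label{propcurve}
For $\Omega=\R$ and any $N$, every Lipschitz datum has a global Lipschitz solution, which is unique on every interval $[0,T)$.
\end{proposition}

\begin{proof}
The equation is $f_t=af_{xx}$ with $a=(1+|f_x|^2)^{-1}$. By Lemma~\ref{lem1d} and scaling, any solution with $|f_x|\leq L$ satisfies
\begin{equation}\label{curveest}
|\partial_x^kf|\leq C_kt^{(1-k)/2}\quad(k\geq1),\qquad|f(t,\cdot)-f_0|\leq C\sqrt t .
\end{equation}
For a classical solution, $p=f_x$ solves $p_t=(ap_x)_x$, so $\sup|p|$ does not increase. Classical solutions are therefore global. Mollifying the datum and using \eqref{curveest} gives existence.

Let $f,\tilde f$ be Lipschitz solutions with the same datum and with slope at most $L$. For $s>0$ and $\mu\in[0,1]$, let $f^\mu$ be the classical solution with $f^\mu(s)=(1-\mu)f(s)+\mu\tilde f(s)$. By \eqref{curveest}, $f^0=f$ and $f^1=\tilde f$. Let $V$ be the component of $(0,\partial_\mu f^\mu)$ normal to the graph of $f^\mu$. Let $\nu=(1+|f^\mu_x|^2)^{-1/2}$ be the first component of the unit tangent. Then
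\[
|\partial_\mu f^\mu|\leq|V|/\nu\leq\sqrt{1+L^2}\,|\partial_\mu f^\mu| .
\]
Let $\kappa$ be the curvature vector. In the normal parametrization of the flow, the linearized equation and the evolution of the tangent give
\[
\nabla_t^\perp V=\Delta^\perp V+\langle V,\kappa\rangle\kappa,\qquad\partial_t\nu=\Delta\nu+|\kappa|^2\nu .
\]
Thus, where $V\neq0$, the quotient $Z=|V|/\nu$ satisfies $(\partial_t-\Delta)Z\leq2\nabla\log\nu\cdot\nabla Z$. So $\sup Z$ does not increase. Integrating in $\mu$, we obtain
\[
\|f(t)-\tilde f(t)\|_{L^\infty}\leq\sqrt{1+L^2}\,\|f(s)-\tilde f(s)\|_{L^\infty}\leq C\sqrt s .
\]
Letting $s\to0$ gives $f=\tilde f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
The case $d=1$ is Proposition~\ref{propcurve}. For $N=1$, a Lipschitz datum has a global solution that is smooth for $t>0$ and has bounded gradient \cite{EH89,EH91}. It is unique by comparison; see \cite[Theorem E.1]{LS}. For $d,N\geq2$, extend the solutions of Theorem~\ref{thm1} by dummy variables and zero components. Data without a solution exist by Theorem~\ref{thm3} and Baire's theorem.
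\end{proof}

\end{document}
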